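\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Sub-exponentially many solutions to the unit equation]{The $S$-unit equation has sub-exponentially many solutions of large height, uniformly over all number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

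\begin{document}

\begin{abstract}
Let $S$ be a set of $s$ places of a number field $K$, including the infinite ones. We prove that $x+y=1$ has $O_\eps(e^{\eps s})$ solutions in $S$-units of height at least $H(\eps)$, with constants independent of $K$ and $S$. In particular, over $\Q$ or any fixed number field there are $e^{o(s)}$ solutions in all. The proof extracts complex analytic arcs from congruences among solutions and ends with an entropy count. As an application, a field of degree $d$ has $e^{o(d)}$ exceptional units unless it has a subfield of bounded index and bounded root discriminant. This gives the sub-exponential bound conjectured by Stewart for all abelian fields.
\end{abstract}

\maketitle

Fix a number field $K$ of degree $d$ and a set $S$ of $s$ places containing the infinite places, so that $d\le 2s$. The \emph{$S$-unit equation} asks for $x,y\in\cO_S^\times$ with $x+y=1$. When $S$ has no finite places, the possible values of $x$ form the set $E_K$ of \emph{exceptional units}. Many Diophantine counting problems reduce to this equation; see \cite{EG}.

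Evertse \cite{Ev} bounded the number of solutions by $3\cdot7^{d+2s}$, and Beukers and Schlickewei \cite{BS} gave the bound $2^{8r+8}$ in any group of rank $r$. Stewart conjectured that the truth is sub-exponential (see \cite[p.~120]{EGST} and \cite{Ni}). To our knowledge, all published general bounds are exponential, even for $K=\Q$.

In the other direction, Erd\H os, Stewart and Tijdeman \cite{EST} predicted that the maximum over $\Q$ is $\exp(s^{2/3+o(1)})$, and Konyagin and Soundararajan \cite{KS} constructed $\exp(s^{2-\sqrt2-o(1)})$ solutions. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently showed that a unit equation in a large fixed number of unknowns can have exponentially many solutions, in fields of bounded root discriminant.

Triantafillou \cite{Tr} used $3$-adic analytic functions to show that $E_K=\emptyset$ when $3$ splits completely and $3\nmid d$. We impose no local condition, and study local expansions at all places of $S$ at once. Write $h$ for the absolute logarithmic Weil height.

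\begin{theorem}\label{main}
For every $\eps>0$ there are constants $H$ and $C$ such that, for every $K$ and $S$, the $S$-unit equation has at most $Ce^{\eps s}$ solutions with $h(x)\ge H$.
\end{theorem}

\begin{remark}
A field of degree $d$ has $e^{O(d(1+H))}$ elements of height at most $H$ \cite{LM}. So the total number of solutions is at most $C_\eps^{\,d}+C_\eps e^{\eps s}$. It is $e^{o(s)}$ whenever $d=o(s)$, and in particular over $\Q$, uniformly in $S$. Exceptional units are treated in Corollary~\ref{cor}.
\end{remark}

\begin{remark}
The proof uses compactness and gives no explicit rate, so it says nothing about the exponent $2/3$. It also leaves open Stewart's conjecture for solutions of bounded height in the fields excluded in Corollary~\ref{cor}.
\end{remark}

We now prove Theorem~\ref{main}. Suppose that it fails. By Evertse's bound, there are $c>0$ and a sequence of pairs $(K,S)$ with $s\to\infty$, each with a set $\Sigma$ of at least $e^{cs}$ solutions, whose least height tends to infinity. We will shrink $\Sigma$ and $c$ finitely many times. Let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and put $n_v=[K_v:\Q_v]/d$. Liouville's inequality reads
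\begin{equation}\label{liou}
\sum_v n_v\log^+\frac1{|\xi-1|_v}\le h(\xi)+\log2\qquad(\xi\ne1).
\end{equation}

\step{Step 1: Lattices.}
A quotient of a Euclidean lattice means its orthogonal projection along the span of a sublattice. Call a lattice \emph{$\kappa$-dense} if every quotient of rank $k$ has covolume at most $\kappa^k$, and \emph{sparse} if every sublattice has covolume at least $1$. We use the canonical (Harder--Narasimhan) filtration and two deep results.
\begin{itemize}
\item A sparse lattice of rank $k$ and covolume $1$ has covering radius $O(\sqrt k)$. Regev and Stephens-Davidowitz \cite[\S6]{RS} deduced this from the slicing conjecture, proved by Klartag and Lehec \cite{KL}.
\item If $A\subset\Z^k$ is finite and $\#(A+A)\le e^t\#A$, then a subset of $A$ of density $e^{-O(t)}$ has affine dimension $O(t)$ \cite[Theorem 1.3]{GGMT}.
\end{itemize}

\begin{lemma}\label{lat}
\textup{(a)} A $\kappa$-dense lattice has a symmetric convex fundamental domain whose uniform measure has covariance of operator norm $O(\kappa^2)$.

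\textup{(b)} A sparse lattice of rank $k$ has at most $O(1+\rho/\sqrt k)^k$ points in any ball of radius $\rho$.

\textup{(c)} For $J\ge3$, a sparse lattice of rank at most $k$ has at most $\exp(O(kJ^{-1}\log J))$ points in any ball of radius $2^{-J}\sqrt k$.
\end{lemma}

\begin{proof}
(a) Let $r$ be the rank. For $Q\succeq0$ of trace $r$, use the quadratic form $I+Q$ and let $U_Q$ be uniform on the Voronoi cell. Let $\lambda_1\ge\dots\ge\lambda_r$ list $\covol^{1/\rk}$ for the graded pieces of the canonical filtration, with multiplicity. Density bounds $\lambda_1^2\cdots\lambda_k^2$ by the product of the $k$ largest eigenvalues of $\kappa^2(I+Q)$, first at the breaks of the filtration and then for all $k$ by concavity. Hence $\sum\lambda_i^2\le2\kappa^2r$. Squared covering radii are subadditive in filtrations, so $\tr(Q\Cov U_Q)=O(\kappa^2r)$. Since $\Cov U_Q$ is continuous in $Q$, Kakutani's fixed point theorem gives a $Q$ that maximizes $Q'\mapsto\tr(Q'\Cov U_Q)$. This maximum is $r\|\Cov U_Q\|$.

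(b) Shrink the norm until each graded piece has covolume $1$, and compare volumes using the covering radius bound.

(c) It suffices to count points in the centred ball of twice the radius. By (b), for some $1\le j<J$ the set $A$ of points of norm at most $2^{-j}\sqrt k$ has doubling $e^{O(k/J)}$. A subset of density $e^{-O(k/J)}$ has dimension $O(k/J)$. Apply (b) to the sublattice generated by its differences.
\end{proof}

\step{Step 2: A first model.}
We may assume that $\Sigma$ lies in one coset of a torsion-free complement $\Gamma$ to the torsion in $(\cO_S^\times)^2$. We may also assume that there are fixed $v_0,v_1\in S$ with
\begin{equation}\label{deep}
|1-y|_{v_0},\ |1-x|_{v_1}\le e^{-h(y)/2s}\qquad\text{on }\Sigma.
\end{equation}

We first arrange that the heights are comparable. Up to $s$ multiplicatively dependent elements of $K$ of height at most $h\ge2$ satisfy a relation with exponents at most $(sh)^{O(s)}$ \cite{LP,LM}. Order $\Sigma$ by $h(y)$, and start a new block whenever the rank of the group generated by the $y$'s so far increases. Keep the largest block, and let $h_1$ be its least height. Each $y$ in it has a power $y^N\ne1$ that is a monomial in at most $s$ numbers of height at most $h_1$, with $N$ and all exponents at most $B=(sh(y))^{O(s)}$. If $v_0$ is finite, its norm is at most $e^{4sh_1}$. The bounds of Matveev \cite{Ma} and Yu \cite{Yu} therefore give
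\[
-\log|y^N-1|_{v_0}\le\exp(s^{O(1)}h_1)\log B.
\]
With \eqref{deep}, this gives $\log h(y)\le s^{O(1)}h_1$.

If $h_1$ is at most a large fixed power of $s$, the heights thus lie in $s^{O(1)}$ dyadic intervals. Otherwise split the block at height $h_1^3$. In either part the heights lie in an interval $[h',\exp\sqrt{h'}]$ with $h'\ge s^{10}$. Suppose a part contains $s$ solutions with consecutive height ratios at least $s^3$. Their $y$'s satisfy a relation with exponents at most $\exp O(s\sqrt{h'})$. Let $y$ have least height among those that occur, with exponent $N$. The relation and \eqref{deep} give $|y^N-1|_{v_0}\le e^{-s^2h(y)/3}$. But $y$ is so close to $1$ that $|y^N-1|_{v_0}\ge\frac12|N(y-1)|_{v_0}\ge e^{-O(sh(y))}$, a contradiction. So again only $s^{O(1)}$ dyadic intervals occur. We may assume that $h_0\le h(y)\le2h_0$ on $\Sigma$, with $h_0\to\infty$.

A \emph{model} consists of a Euclidean lattice $\Lambda$, a homomorphism $(u_1,u_2)\colon\Lambda\to\Gamma$, a base point $(x_0,y_0)$, and a finite subset of $\Lambda$ that $z\mapsto(x_0u_1(z),y_0u_2(z))$ maps injectively to solutions. We identify this subset with its image and again call it $\Sigma$. Put $V=\Lambda\otimes\R$, and identify functionals with vectors. The model has \emph{size} $L$ if $\Sigma$ lies in a ball of radius $\sqrt s$ and every sublattice has covolume at least $e^{-Ls}$.

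\begin{lemma}\label{first}
After shrinking $\Sigma$, there is a model of rank at most $2s$ and size $O(\log\min(h_0,s))$.
\end{lemma}

\begin{proof}
Use the coordinates $(sn_v/h_0)(\log|x|_v,\log|y|_v)$ for $v\in S$. Solutions have $\ell^1$-norm $O(s)$. Rounding to the nearest multiple of a large constant $M$ produces $\exp(O(sM^{-1}\log M))$ vectors, so we may assume that $\Sigma$ has diameter $O(\sqrt s)$. Let $\Lambda$ be generated by $\Sigma-\Sigma$. By Blichfeldt's theorem and rescaling, it suffices to show that $\Lambda$ has at most $\min(h_0,s)^{O(s)}$ points of norm $O(\sqrt s)$.

This ball is covered by $h_0^{O(s)}$ cubes of side $1/h_0$. Differences within a cube have height $O(1)$, so each cube contains $e^{O(s)}$ points. This settles the case $h_0\le s^{10}$.

Suppose that $h_0>s^{10}$ and that there are more than $s^{100s}$ points. By the Steinitz rearrangement lemma, each is joined to $0$ by steps from $\Sigma-\Sigma$ within the ball of radius $s^2$. That ball therefore contains $s^{100s}$ points of word length at most $s^{100s}$. Two of them are within distance $s^{-10}$. For their difference $z$, the numbers $u_1(z),u_2(z)$ have height at most $h_0s^{-9}$, and by \eqref{deep} they are within $e^{-h_0/3s}$ of $1$ at $v_1,v_0$ respectively. By \eqref{liou} both equal $1$, a contradiction.
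\end{proof}

\step{Step 3: Stable models.}
From now on $L$ is large, $\kappa=L^2$, and $\ll$ and $\asymp$ allow factors $L^{O(1)}$.

A sublattice $\Lambda'\subset\Lambda$ has \emph{complexity} at most $M$ if it has index at most $e^M$ in the common kernel of functionals $\ell_i$, integral on $\Lambda$, with $\sum\log(2+\|\ell_i\|)\le M$. A \emph{gauge} of complexity at most $M$ consists of these data and possibly further real functionals, also counted in the sum. Its \emph{value} at $z$ is the class $z+\Lambda'$ together with the integer parts of all its functionals at $z$. Complexities add under intersection. If $z$ is random with covariance at most $\sigma^2I$, the value has entropy $O(M\log(2+\sigma))$.

\begin{lemma}\label{stable}
Suppose $\Sigma$ has a model of size $L$ and rank $r_0\le3s$, and put $\epsilon=(\log L)^{-1/2}$. Then a subset of $\Sigma$ has a model $\Lambda$ of rank at most $r_0+\epsilon s$, with a point $o\in V$ and a random solution $z$ whose point masses are at most $e^{4\epsilon s}/\#\Sigma$, such that:
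\begin{enumerate}
\item[(i)] $\Lambda$ is $\kappa$-dense, and $\kappa^{-1}\ker(u_1,u_2)$ is sparse.
\item[(ii)] $\Pr(|\ip e{z-o}|>t)\le4e^{-t^2/L^2}$ for unit vectors $e$.
\item[(iii)] $\Cov z\succeq I/10$. If $\Pr(A)\ge e^{-m}$ with $m\ge2$, then $\Cov(z\mid A)$ has $\ll m$ eigenvalues below $1/10$.
\item[(iv)] Let $A$ be such an event, lying in a coset $z_A+\Lambda'$, and let $\phi$ be a homomorphism on $\Lambda'$. If $\phi$ is trivial on $A-z_A$, it is trivial on a sublattice of complexity $\ll m\log m$. If $\phi$ takes values in $\R$ or $\R/\Z$ and $|\phi|\le\rho$ on $A-z_A$, then on such a sublattice it is given by a functional of norm at most $\rho\exp(L^{O(1)}m)$. For $\R/\Z$ we assume that this bound is less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=L^{-2}$ and $\chi(\Lambda)=\rk\Lambda\cdot\log\kappa-\log\covol\Lambda$. Let $\chi^+(\Lambda)\ge0$ be the maximum of $\chi$ on sublattices. Among all models of subsets $\Sigma'\subset\Sigma$ and all $o$, choose one for which
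\[
\Psi=\log\sum_{z\in\Sigma'}e^{-\eta\|z-o\|^2}-\eta\chi^+(\Lambda)-\epsilon\rk\Lambda
\]
is within $\eta/10$ of the supremum. Give $z$ probability proportional to $e^{-\eta\|z-o\|^2}$. Comparison with the given model shows that $\Psi\ge\log\#\Sigma-\epsilon r_0-\epsilon^2s$. This gives the bounds on the rank and point masses.

Replacing $o$ by $o+a$ shows that $\E e^{2\eta\ip a{z-o}}\le2e^{\eta\|a\|^2}$, which gives (ii).

Suppose the last graded piece of $\Lambda$ has rank $k$ and covolume greater than $(\kappa/3)^k$. With probability $1-O(1/L)$, the projection of $z$ to this quotient lies in a ball of radius $L^{3/2}\sqrt k$. By Lemma~\ref{lat}(c), some fibre has probability at least $e^{-\epsilon k/2}$. Restricting to it increases $\Psi$ by at least $\epsilon k/2$, which is impossible. So $\Lambda$ is $\kappa/3$-dense, and $\chi^+(\Lambda)=\chi(\Lambda)$. If the kernel had a sublattice with $\chi>0$, the quotient by its saturation would increase $\Psi$ by at least $\epsilon$. This proves (i).

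Suppose $\Cov(z\mid A)\preceq I/10$ on a subspace of dimension $k$. Double the norm on that subspace, and move that component of $o$ to the conditional mean. The lattice stays $\kappa$-dense, so $\chi^+$ drops by $k\log2$. By Jensen's inequality,
\[
\eta k(\log2-0.4)\le\eta/10-\log\Pr(A).
\]
This proves (iii); when $\Pr(A)=1$ it forces $k=0$.

For (iv), compare with a model of $A$. In the first case its lattice is $\ker\phi$. In the others it is $\{(z,t)\in\Lambda'\times\R: t\text{ represents }\phi(z)\}$, with squared norm $\|z\|^2+t^2/\rho^2$. The comparison gives a sublattice $N$ of the new lattice with $\chi(\Lambda)-\chi(N)\ll m$. If $N$ met the $t$-axis nontrivially, then $\chi(N)\le\chi(\Lambda)+\log(\kappa\rho)$, which our assumption excludes. So $N$ is the graph of a functional $\ell$ on some $\Lambda''\subset\Lambda'$ (with $\ell=0$ in the first case), and
\[
\chi(N)=\chi(\Lambda'')-\tfrac12\log(1+\|\ell\|^2/\rho^2).
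\]
This bounds $\|\ell\|$. Let $\iota$ be the index of $\Lambda''$ in its saturation. Let $D$, of rank $k$, be the lattice of integral functionals that vanish on $\Lambda''$. Then
\[
\log\iota+k\log\kappa+\log\covol D=\chi(\Lambda)-\chi(\Lambda'')\ll m .
\]
Since $\covol D\ge(3/\kappa)^k$, each of $k$, $\log\iota$ and $\log\covol D$ is $\ll m$. Nonzero vectors of $D$ have norm at least $1/\kappa$, so Minkowski's second theorem gives the bound on complexity.
\end{proof}

\step{Step 4: Local expansions have small entropy.}
Work in a model from Lemma~\ref{stable}. For $v\in S$, write $\lesssim$ for $\le$ if $v$ is finite, and for $\le$ up to an absolute constant if $v$ is infinite. Permuting $0,1,\infty$ replaces $(u_1,u_2)$ by monomials in them.

\begin{lemma}\label{local}
There are numbers $\delta_v\asymp\max_i\|\log|u_i|_v\|$ and a function $M(n)$, with $M(1)\ll1$ and $\log M(n)=O_L(\log^2 2n)$, with the following properties. Put $q=e^{-\delta_v}$. Call level $n$ \emph{available} at $v$ if $\delta_v>0$ and, when $v$ is infinite, $\delta_v\ge M(n)$.

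If level $1$ is available then, after permuting $0,1,\infty$, there are $\lambda\in K$ with $|\lambda|_v\lesssim1$ and events $A,B$ of probability at least $\exp(-L^{O(1)})$ such that
\[
|\lambda|_v\lesssim|x/y|_v\lesssim|\lambda|_v\ \text{ on }A,\qquad |x/y|_v\lesssim|\lambda|_vq^4\ \text{ on }B.
\]
For each available $n$ there is a gauge $G_n$ of complexity at most $M(n)$. The sublattices $\Lambda_n$ of these gauges decrease, and on $\Lambda_n$:
\begin{itemize}
\item for finite $v$, $|u_1-1|_v\le q^n$ and $|u_2-1|_v\le|\lambda|_vq^n$;
\item for infinite $v$, $u_1=\exp(q^nX)$ and $u_2=\exp(\lambda q^nY)$, where $X,Y$ are complex functionals of norm at most $1$ whose real and imaginary parts belong to $G_n$.
\end{itemize}
In particular, if $G_n$ has the same value at $z$ and $z'$, then $|u_i(z-z')-1|_v\lesssim q^n$, also in the original coordinates.
\end{lemma}

\begin{proof}
Let $\Delta=\max_i\|\log|u_i|_v\|$. If $\Delta=0$, or if $v$ is infinite and $\Delta$ is below a large power of $L$, put $\delta_v=\Delta$; no level will be available. Otherwise define the \emph{type} of a solution to be
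\[
(t_1,t_2,t_3)=(\log^+|1/x|_v,\ \log^+|1/y|_v,\ \log^+|x|_v),
\]
rounded down if $v$ is infinite. Types lie on the three coordinate rays, up to a bounded error for infinite $v$. By (ii), (iii) and the Paley--Zygmund inequality, two independent solutions have types at distance $\asymp\Delta$ with probability $p\gg1$.

Let $t$ be largest with $\Pr(t_1\ge t)\ge p/20$. If $t>0$, then $|y-1|_v\lesssim e^{-t}$ on this event. Apply (iv) to $u_2$ modulo the corresponding congruence subgroup, or to the logarithmic modulus and argument of $u_2$. We get a gauge of complexity $\ll1$ that determines $\min(t_1,t)$, up to $\ll1$ possibilities. (For infinite $v$ and $t\ll1$ this is trivial.) So $\min(t_1,t)$ has entropy $\ll1$, and likewise for $t_2,t_3$. Hence the types of probability at least $\exp(-L^{O(1)})$ carry all but $p/3$ of the mass, and two of them are at distance $\asymp\Delta$.

Call these types $A$ and $B$, with $B$ the farther from the origin. Permute so that $B$ is on the first ray and $A$ is on the first or third. Put $4\delta_v=t_1(B)-t_1(A)$, and let $\lambda$ be a value of $x/y$ on $A$.

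Any two solutions $z,z_0$ satisfy
\begin{equation}\label{eq}
(x/y)(z_0)\cdot\bigl(u_1(z-z_0)-1\bigr)+\bigl(u_2(z-z_0)-1\bigr)=0.
\end{equation}
On differences from $B$ we have $|u_2-1|_v\lesssim|\lambda|_vq^4$. Apply (iv), and restrict $A$ to the most likely value of the resulting gauge. Now \eqref{eq} controls $u_1$ on differences from this event, and we apply (iv) again. This gives level $3$ with complexity $\ll1$. Here and below, availability ensures that the losses at an infinite place total at most $q^{-1}$.

Suppose level $n\ge3$ has been reached with complexity $M$. Put $\xi=u_1-1$ and $\upsilon=(u_2-1)/\lambda$ for finite $v$; these are additive on $\Lambda_n$ modulo elements of absolute value at most $q^{2n}$. Put $\xi=q^nX$ and $\upsilon=q^nY$ for infinite $v$. Restrict $A$ and $B$ to the most likely values of $G_n$, obtaining events of probability at least $\exp(-L^{O(1)}M)$. By \eqref{eq}, on differences from these events we have, respectively,
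\[
|\upsilon+\alpha\xi|_v\lesssim q^{2n},\qquad|\upsilon+\beta\xi|_v\lesssim q^{2n},
\]
where $1\lesssim|\alpha|_v\lesssim1$ and $|\beta|_v\lesssim q^4$. Apply (iv) to both forms and solve for $\xi,\upsilon$. This gives level $2n-1$ with complexity $\ll M\log M$. Each level also supplies all lower levels, and the bound on $M(n)$ follows.
\end{proof}

\step{Step 5: Making $L$ bounded.}
Put $\fh=\sum_{v\in S}n_v\delta_v$. For independent solutions $z,z'$ we have $\E\,h(u_i(z-z'))\ll\fh$. Since \eqref{eq} recovers a solution from these ratios, $\fh\gg h_0$.

Let $U$ be uniform on the fundamental domain of Lemma~\ref{lat}(a). If $p\in V$ is random and independent of $U$, there is a unique $z\in\Lambda$ with
\begin{equation}\label{round}
z=p+U-U'
\end{equation}
and $U'$ in that domain. Then $U'$ is also uniform and independent of $p$.

Suppose $L=O(\log\min(h_0,s))$. Take $p$ standard Gaussian in \eqref{round}, so that the point masses of $z$ are at most $\covol\Lambda$. The places where level $1$ is unavailable contribute $o(\fh)$ to $\fh$. Among the others, choose the $\lceil s/L^a\rceil$ with largest $n_v\delta_v$ (or all of them, if there are fewer), where $a$ is a large constant. They contribute at least $\fh/2L^a$. Record the value of $G_1$ at these places, and record each $\log|u_i(z)|_v$ to precision $\delta_v/L^{a+1}$.

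This record has entropy $O(s\log L)$. By \eqref{liou} it determines $(u_1(z),u_2(z))$. By (i) and Lemma~\ref{lat}(b), each value of that pair comes from $e^{O(s)}$ points of norm $O(\kappa\sqrt s)$. So with probability at least $1/2$, $z$ lies in a set of size $L^{O(s)}$. Hence $\chi(\Lambda)=O(s\log L)$. Keeping the solutions within $O(L\sqrt s)$ of $o$ and rescaling, we obtain a model of size $O(\log L)$.

Start from Lemma~\ref{first} and iterate until $L$ is a large constant. The sum of the numbers $\epsilon=(\log L)^{-1/2}$ along the way is then as small as we like. So we may assume that Lemmas~\ref{stable} and~\ref{local} hold with $L$ \emph{fixed}, that the random solution has point masses at most $e^{-cs}$, and that $\fh\to\infty$.

\step{Step 6: Two random constructions.}
Pass to an ultraproduct of the sequence. Thus $s$ and $\fh$ are infinite, constants are standard, and ``almost every'' refers to Loeb measure. Let $\mu$ be the probability measure $\mu(v)=n_v\delta_v/\fh$ on $S$. The places above a fixed place of $\Q$ with $\delta_v$ below a fixed bound have infinitesimal measure. So for almost every $v$:
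\begin{equation}\label{reg}
\text{all standard levels are available, and $|m|_v=q^{o(1)}$ for all standard $m\ge1$.}
\end{equation}
Choose an infinite level $n_\infty$ that is available outside a set of infinitesimal measure.

Write $u$ for the original $u_1$, and extend $\log|u|_v$ linearly to $V$. For $\delta_v>0$ put $e_v=\bigl|\log|u|_v\bigr|/\delta_v$. Let $\nu$ be the law of the difference of two independent solutions. It is centred and sub-Gaussian, and under $\nu$ the point masses of $u$ are at most $e^{-cs}$. The vector $U$ is log-concave with bounded covariance, so its marginals have exponential tails.

We use the following fact. If $z\sim\nu$ and an observation has mutual information at most $\epsilon s$ with $z$, then outside an event of probability $O(\epsilon)$,
\begin{equation}\label{info}
\text{the conditional probability of the value $u(z)$ is infinitesimal.}
\end{equation}
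Indeed, the positive part of the log-ratio of conditional to unconditional probability has mean at most $\epsilon s+1$, and Markov's inequality applies.

The first construction is a factor $g$ that cancels the rare large poles caused by rounding. Fix a large constant $n$, and then a much larger constant $C_1$. Let $z_1\sim\nu$ be independent of $U$. Put $m_v=0$ if, at both $U$ and $z_1$, we have $e_v\le n$ and all functionals of $G_{64n}$ are at most $C_1$ in absolute value. Otherwise put $m_v=\lceil64n+e_v(U)+e_v(z_1)\rceil$. Call $v$ \emph{lost} if level $n_\infty$ is unavailable or $m_v>n_\infty$. Record which places are lost. At the others record $m_v$ and, if $m_v>0$, the value of $G_{m_v}$ at $z_1$.

For $m>0$ we have $\Pr(m_v=m)\ll e^{-c'm}$, with $c'>0$ independent of $n$. So the record has entropy
\[
\ll s\sum_{m\ge64n}e^{-c'm/2}M(m),
\]
an arbitrarily small multiple of $s$. Let $z_2$ be a conditionally independent copy of $z_1$ given $U$ and the record, and put
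\[
g=u(z_1)-u(z_2).
\]
By \eqref{info}, $\Pr(g=0)<0.01$. At a place that is not lost,
\begin{equation}\label{g}
|g|_v\,q^{-e_v(U)}\lesssim q^{-2n}\ \text{ if }m_v=0,\qquad |g|_v\,q^{-e_v(U)}\lesssim q^{64n}\ \text{ if }m_v>0.
\end{equation}

The second construction discounts directions shared by many places. Put
\[
Q=s\int\sum_{m\le n_\infty}c_m\sum_{\ell\in G_m}\ell\otimes\ell\;d\mu,
\]
integrating over the places where level $n_\infty$ is available. The standard sequence $c_m>0$ is chosen so that $\tr Q$ is a small multiple of $s$. Let $z\sim\nu$, observe $\mathcal Y=Q^{1/2}z+(\text{standard Gaussian})$, and let $z'$ be a conditionally independent copy of $z$. The mutual information is $\ll\tr Q$, so \eqref{info} holds with probability at least $1/2$. Comparison with the linear estimator $(I+Q)^{-1}Q^{1/2}\mathcal Y$ gives
\begin{equation}\label{pin}
\E\,(z-z')^{\otimes2}\preceq O(1)\,(I+Q)^{-1}.
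\end{equation}

\step{Step 7: Analytic arcs.}
For a character $\psi$ of $\Lambda$, write $\psi(g)=\psi(z_1)-\psi(z_2)$.

\begin{lemma}\label{arc}
There is a constant $C$ such that, for every standard $N$, there is an internal set $S'$ of places with $\mu(S')\ge1/2$ and the following data. Each $v\in S'$ has vectors $a_v,b_v\in V$ of norm at most $C$, and characters $\psi_t(z)=\zeta(z)\exp\ip{W(t)}z$ of $\Lambda$, where $|\zeta|=1$ and $W$ is holomorphic with $\|W\|\le C$ on $|t|<2$. They satisfy:
\begin{enumerate}
\item[(a)] $s\int_{S'}(\ip{a_v}e^2+\ip{b_v}e^2)\,d\mu\le C\|e\|^2$ for all $e\in V$.
\item[(b)] $\ip{W(t)}{a_v}=i(t+\theta_v)$ with $\theta_v$ real, and $\operatorname{Re}\ip{W(t)}{b_v}\ge1$.
\item[(c)] $\Pr(|\psi_0(g)|<1/C)\le0.02$.
\item[(d)] For any joint distribution of at most $N$ points $z_j\in\Lambda$ with $\E z_j^{\otimes2}\preceq NI$ and coefficients $c_j\in\{0,\pm1\}$,
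\[
\Pr\Bigl(\sum c_ju(z_j)=0\ \text{ and }\ \sup_{|t|\le1}\Bigl|\sum c_j\psi_t(z_j)\Bigr|>1/N\Bigr)\le1/N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A formal arc.} Fix $v$ satisfying \eqref{reg}. The standard part of $\log_q|\cdot|_v$ is a valuation, even if $v$ is infinite. The elements of $K$ of valuation $>-\infty$, modulo those of valuation $+\infty$, form a valued field of residue characteristic $0$ and cardinality at most the continuum. By Kaplansky's theorem \cite{Ka}, it embeds in the field $\mathbb K=\C((T^{\R}))$ of Hahn series.

By \eqref{liou}, the positive part of the valuation of $u(z_1-z_2)-1$, on the event that this number is nonzero, has bounded mean over $\mu$ and $z_1,z_2$. The same holds for the pair $z,z'$ of \eqref{pin}. Discarding a null set of places, we may assume that, almost surely, these numbers vanish in $\mathbb K$ only if they vanish in $K$.

Let $\Lambda^f$ be the group on which $e_v$ and the functionals of all standard gauges are finite. On $\Lambda^f$ write
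\[
u(z)=\gamma(z)\,T^{\tau(z)}\exp w(z),\qquad \gamma(z)\in\C^\times,\quad w=\sum_{\alpha>0}w_\alpha T^\alpha .
\]
The homomorphisms $\gamma,\tau$ are trivial on $\Lambda^f\cap\Lambda_1$, and $w_\alpha$ is trivial on $\Lambda^f\cap\Lambda_m$ for $m>\alpha$. The quotients of $\Lambda^f$ by these subgroups are finitely generated. So $w$ has well-ordered support, and each $w_\alpha$ is a complex combination of integral gauge functionals.

Let $\cH$ be the complex Hilbert space generated by the standard gauge functionals modulo infinitesimal vectors. Its elements can be evaluated almost surely on any random vector with bounded second moment matrix.

\emph{Finitely many parameters.} We claim that
\begin{equation}\label{param}
w=\mathcal W(\sigma(T)),
\end{equation}
where $\mathcal W$ is a holomorphic map from a polydisc about $0$ in some $\C^k$ to $\cH$, with $\mathcal W(0)=0$, and $\sigma(T)$ is a tuple of series of positive valuation.

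In the permuted coordinates of Lemma~\ref{local}, the maps $\xi=\log u_1$ and $\upsilon=\lambda^{-1}\log u_2$ on $\Lambda^f\cap\Lambda_1$ are likewise series with coefficients in $\cH$. Here and below, division by $\lambda$ is performed in power series, so it makes sense even if $\lambda$ vanishes in $\mathbb K$. Restrict $A$ and $B$ to cosets of $\Lambda_1$ of positive measure, and choose a typical base point in each. For almost every $z$ in either event, \eqref{eq} becomes
\[
\lambda^{-1}\bigl(e^{\lambda(\ip\upsilon{z-o}+\upsilon_0)}-1\bigr)+\beta\bigl(e^{\ip\xi{z-o}+\xi_0}-1\bigr)=0.
\]
The scalars $\xi_0,\upsilon_0,\beta\in\mathbb K$ depend on the event. The first two have positive valuation. The constant term of $\beta$ is some $\beta_0\ne0$ for $A$, and is $0$ for $B$.

Regard these scalars and $\lambda$ as complex parameters near their constant terms. By Lemma~\ref{stable}(ii), the left sides define a holomorphic map from $\cH^2$ times the parameter space to $L^2(A)\oplus L^2(B)$. Its derivative in $(\xi,\upsilon)$ at the base point is
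\[
(\xi,\upsilon)\longmapsto\bigl(\ip{\upsilon+\beta_0\xi}{z-o}|_A,\ \ip\upsilon{z-o}|_B\bigr).
\]
By Lemma~\ref{stable}(iii), this has finite-dimensional kernel and closed range. Project the equations onto the range. The implicit function theorem expresses $(\xi,\upsilon)$ holomorphically in terms of its kernel component and the parameters.

The formal solution obeys the same formula. Indeed, if two formal solutions had the same kernel component and parameters, a nonzero difference between them would have valuation greater than itself. Finally, $w$ differs from an integer combination of $\xi$ and $\lambda\upsilon$ by a combination of the functionals of $G_1$, whose coefficients we adjoin as parameters. This proves \eqref{param}.

\emph{A complex variety.} Adjoin to $\sigma(T)$ the series $T^{\tau_i}$, where $\tau_i>0$ run through a basis of $\tau(\Lambda^f)$. Then $T^{\tau(z)}$ corresponds to a Laurent monomial $\sigma^{\tau(z)}$. The kernel of the substitution $\C\{\sigma\}\to\mathbb K$ is prime, so it defines an irreducible analytic germ. Let $Z$ be the connected smooth locus of a small representative, with the coordinates just adjoined nonzero. For $\sigma\in Z$ put
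\[
\psi_\sigma(z)=\gamma(z)\,\sigma^{\tau(z)}\exp\ip{\mathcal W(\sigma)}z .
\]
By the analytic Nullstellensatz, finitely many random points with bounded second moments almost surely satisfy
\begin{equation}\label{iff}
\sum c_ju(z_j)=0\text{ in }\mathbb K\iff\sum c_j\psi_\sigma(z_j)=0\text{ for all }\sigma\in Z.
\end{equation}

\emph{Nondegeneracy.} The $w_\alpha$ span an infinite-dimensional space modulo the null vectors of the form $(I+Q)^{-1}$. Otherwise those with $\alpha<m$ would span, for some standard $m$. By \eqref{pin}, null vectors vanish almost surely on $z-z'$. So $u(z-z')=1$ in $\mathbb K$ almost surely on the event $z\equiv z'\pmod{\Lambda_m}$. The class modulo $\Lambda_m$ has bounded entropy, so the conditional probability of the class of $z$ given $\mathcal Y$ is almost surely not infinitesimal. By \eqref{info}, the congruence and $u(z)\ne u(z')$ then hold together with positive probability. This contradicts the choice of $v$.

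We can therefore choose vectors $a_1,a_2$, each equal to $(I+Q)^{-1}$ applied to a real combination of gauge functionals and each orthogonal to the functionals of $G_1$, such that the series $\ip w{a_j}$ are linearly independent over $\C$. No nontrivial combination of the functions $f_j=\ip{\mathcal W}{a_j}$ is constant on $Z$. So their real parts are linearly independent over $\R$.

Choose $\sigma_0\in Z$ where $\operatorname{Re}f_2\ne0$ and $\operatorname{Re}f_1/\operatorname{Re}f_2$ has nonzero differential. By \eqref{iff} and Fubini's theorem, we may also require $\Pr(\psi_{\sigma_0}(g)=0)\le0.01$. Let $r$ be the value of the ratio at $\sigma_0$. Then $f=f_1-rf_2$ has $\operatorname{Re}f(\sigma_0)=0$ and $df(\sigma_0)\ne0$. For small $\rho>0$, choose a holomorphic disc $\sigma_t$ in $Z$, $|t|<3$, with $f(\sigma_t)=f(\sigma_0)+i\rho t$. Put $a_v=(a_1-ra_2)/\rho$, and let $b_v$ be a suitable multiple of $a_2$.

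On this disc, $\gamma(z)\sigma_t^{\tau(z)}$ is a unitary character times the exponential of a combination of the functionals of $G_1$. Adding that combination to $\mathcal W(\sigma_t)$ gives $W(t)$. Lift the character and the Taylor coefficients of $W$ to internal objects, correcting infinitesimally to make (b) exact. Then (b) and (c) hold, and \eqref{iff} gives (d) for every standard $N$.

So almost every $v$ has such data for all $N$, with some standard bound on all the constants, including the levels and coefficients that define $a_v,b_v$. For a given bound and a given $N$, the existence of such data is an internal condition. By countable additivity, one bound works for every $N$ on a set of measure at least $1/2$. Finally, (a) follows from the definition of $Q$ and from $(I+Q)^{-1}Q(I+Q)^{-1}\preceq I$.
\end{proof}

\step{Step 8: A sum with too much entropy.}
We choose large constants $D$ and $\omega$, in this order, then a range $j_0\le j\le j_1$ with $j_0$ large, and then $N$. Apply Lemma~\ref{arc}. Put $R=2^j$, where $j$ is selected below.

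Sample places independently from $\mu$ conditioned on $S'$, in $R^3$ blocks of $\lfloor\omega js/(4D^2R^5)\rfloor$ samples each. For every block and every $1\le l\le R<k\le2R$, construct a \emph{term} as follows, using fresh randomness each time. Choose a uniform sign $\eps_v$ for each sample $v$ in the block, and put
\[
p=D\sum_{v\in\text{block}}\eps_v(la_v+kb_v).
\]
Round to $z=p+U-U'$ as in \eqref{round}, and form factors $g,g'$ from $U,U'$ as in Step~6. The term is $u(z)gg'$. Let $F\in K$ be the sum of all $R^5$ terms.

\emph{The vectors $p$ are uniformly small in most directions.} For a unit vector $e$, let $P(e)$ be the maximum of $|\ip pe|$ over all terms. Put $c_v=|\ip{a_v}e|+|\ip{b_v}e|$, so that $s\E c_v^2\le4C$ by (a).

In a given term, the samples with $2DRc_v\le1$ contribute a sum of independent symmetric variables bounded by $1$, with variance $O(C\omega j/R^3)$. By Bennett's inequality, the expected excess of its absolute value over $2$ is $O((C\omega j)^2/R^6)$. So these samples contribute at most $3$ to $\E P(e)$. The other samples contribute at most $\omega j\,\beta_j(e)$, where
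\[
\beta_j(e)=s\,\E\Bigl[\frac{c_v}{2DR}\,1_{\{2DRc_v>1\}}\Bigr],\qquad\sum_j\beta_j(e)\le2s\E c_v^2\le8C.
\]
In particular,
\begin{equation}\label{crude}
\E P(e)\le3+8C\omega j\quad\text{for every unit vector }e.
\end{equation}
Now let $e$ be random: choose a place from $\mu$, and then, with equal probability, the direction of $\log|u|_v$ or of a random functional of $G_{64n}$. (Omit undefined directions.) Since $\sum1/j$ diverges, if $j_1$ is large there is $j\in[j_0,j_1]$ with $\omega j\,\E\beta_j(e)\le1$. Fix this $j$. Then $\E P(e)\le4$ on average over $e$, a bound independent of $C$, $D$ and $\omega$.

\emph{Upper bound.} Let $P_v$ be the maximum of $e_v(p)$ over all terms. Let $S''$ be the set of places that are lost for no factor, that have $P_v\le4n$, and where all functionals of $G_{64n}$ are at most $C_1$ in absolute value on every $p$. Since $n$ and $C_1$ are large, with probability at least $0.99$ we have $\mu(S'')\ge1/2$ and $\int P_v\,d\mu\le n$, and the lost places contribute at most $\fh$ to $\sum n_v\log^+|F|_v$. The last assertion follows from Cauchy--Schwarz, since the lost places have infinitesimal expected measure. Put $F^*=F$ on this event, and give $F^*$ a dummy value otherwise.

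By \eqref{g}, at a place that is not lost each term is $\lesssim q^{-4n-P_v}$. Let $v\in S''$. If $m_v>0$ for $g$ or $g'$, the term is $\lesssim q^{58n}$. Otherwise it is a signed sum of four monomials $u(\cdot)$ of absolute value at most $q^{-8n}$, whose gauge values under $G_{64n}$ lie in a fixed set of bounded size. Record $S''$ and, for each $v\in S''$, the signed number of such monomials with each gauge value.

If $F,F'$ have the same record, they agree at each $v\in S''$ to within $q^{56n}$, up to a factor $O(R^5)$ at infinite places. Hence
\[
\sum_vn_v\log|F-F'|_v\le(6n+2-28n)\fh+O(\log R)<0,
\]
and the product formula gives $F=F'$. Counting records bounds the entropy:
\begin{equation}\label{upper}
\mathbf H(F^*)\le C_2\,js,
\end{equation}
where $C_2$ is independent of $D$ and $\omega$.

\emph{Lower bound.} Order the terms by decreasing $k$. Fix a term with labels $(l,k)$ and a sample $v$ in its block. Let $\mathcal F$ consist of the list of samples, $F^*$, and all the random data of the earlier terms. We claim that the sign $\eps_v$ of this term satisfies
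\begin{equation}\label{bit}
\mathbf H(\eps_v\mid\mathcal F)\le\log2-0.1.
\end{equation}

Condition on the place $v$, but not on the other samples. Let $\Phi(t)$ be the sum of the present and all later terms, with $u$ replaced by the character $\psi_t$ attached to $v$. For a smooth probability density $\varphi$ supported near $0\in\R$, put
\[
\Theta=\int\varphi(t)\,\Phi(t)\,e^{-D\ip{W(t)}{la_v+kb_v}}\,dt .
\]
By (b), the last factor has modulus at most $e^{-DR}$. For each term write
\[
\psi_t(z)\psi_t(g)\psi_t(g')=f(t)\exp\ip{W(t)}{p_v},
\]
where $p_v$ is the contribution of our sample to $p$, which is zero in other blocks. Let $\|f\|$ be the supremum on $|t|\le1$.

The factor of $f$ that comes from $U,U',g,g'$ has a bounded moment of some order $\alpha>0$, depending only on $C$ and $L$, because of the exponential tails. The remaining factor is $\exp\ip{W(t)}{p-p_v}$. We bound its exponent through the Taylor coefficients of $W$, whose norms are summable. In our block its supremum has mean square $O_C(\omega j/R^3)$, so with probability close to $1$ it is at most $1$ for all $R^2$ terms. In the other blocks it is at most $R/2$ for all terms with probability close to $1$, by \eqref{crude}. Therefore the other blocks, and the terms of our block whose sign at $v$ is $-1$, contribute negligibly to $\Theta$ when $j_0$ is large.

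If $\eps_v=1$, the present term contributes $\int\varphi f$. By (c), there is $\rho>0$ depending only on $C$ and $L$ such that $|f(0)|\ge\rho$ and $\|f\|\le1/\rho$ with probability at least $0.95$. Take $\varphi$ supported in $|t|\le\rho^2/10$. Then $|\int\varphi f|\ge\rho/2$ on this event.

Any other term of our block with sign $1$ has labels $(l',k')\ne(l,k)$ with $k'\le k$. By (b) and $m$ integrations by parts, it contributes
\[
O_{m,C,\varphi}\Bigl(\|f\|\,(1+D|l'-l|)^{-m}e^{-D(k-k')/2}\Bigr).
\]
Fix $m>1/\alpha$ and take moments of order $\alpha\le1$. For large $D$, the total of these contributions and the negligible ones is at most $\rho/10$ with probability at least $0.99$. Thus, with probability at least $0.9$, $F^*$ is not the dummy value and
\[
|\Theta|\ge0.4\rho\ \text{ if }\eps_v=1,\qquad|\Theta|\le0.1\rho\ \text{ if }\eps_v=-1.
\]

Take two copies of the whole construction, conditionally independent given $\mathcal F$. Unless $F^*$ is the dummy value, the sums of their present and later terms are equal in $K$. This is a relation among at most $8R^5$ monomials, whose exponents have second moments bounded in terms of the constants chosen before $N$. By (d), the two values of $\Theta$ differ by at most $1/N$, except with probability $1/N$. So the two signs agree with probability at least $3/4$, and Fano's inequality gives \eqref{bit}.

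The terms are independent given the samples, and all signs are independent. Summing \eqref{bit} by the chain rule gives
\[
\mathbf H(F^*)\ge0.1\,R^5\Bigl\lfloor\frac{\omega js}{4D^2R^5}\Bigr\rfloor\ge\frac{\omega js}{50D^2}.
\]
For $\omega>50D^2C_2$ this contradicts \eqref{upper}. Theorem~\ref{main} is proved. \qed

\begin{remark}
The geometric picture behind the proof is that exponentially many solutions would make $K$ resemble the function field of an arithmetic surface with one cusp for each place of $S$. Its units would give the intersection matrix of the cusps a kernel of linear dimension. By the Hodge index theorem this kernel is a second eigenspace, and Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} showed that second eigenspaces of connected graphs of bounded degree have sublinear dimension. Step~8 replaces that argument, since no surface is actually available. Treating exponents as local analytic variables goes back to Skolem, as in \cite{Tr}. The reduction in Step~7 is that of Lyapunov--Schmidt and Kuranishi, \eqref{round} is dithered quantization, and the Gaussian observation in Step~6 follows El Alaoui and Montanari's account \cite{EM} of Eldan's stochastic localization.
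\end{remark}

We end with the application to exceptional units.

\begin{corollary}\label{cor}
For every $\eps>0$ there is $B$ such that every number field $K$ of degree $d$ satisfies $\#E_K\le e^{\eps d}$, unless $K$ has a subfield $F$ whose index in $K$ and whose root discriminant are both at most $B$. In particular, $\#E_K\le e^{o(d)}$ for abelian fields, and for fields of prime degree whose root discriminant tends to infinity.
\end{corollary}

\begin{proof}
We may assume that $d$ is large, since otherwise $F=\Q$ works. If $\#E_K>e^{\eps d}$, Theorem~\ref{main} shows that half of the exceptional units have bounded height. Round their logarithmic embeddings as in Lemma~\ref{first}, and divide the most frequent class by one of its members. This gives a set $A\ni1$ of at least $e^{\eps d/2}$ algebraic integers whose conjugates are bounded by some $M=M(\eps)$.

Let $F=\Q(A)$, and let $E$ be the $\Q$-span of $A$. Distinct algebraic integers of $K$ are at distance at least $\sqrt d$ in the Minkowski embedding, so packing gives $\dim E\ge c(\eps)d$. Hence $[K:F]$ is bounded. The linear Kneser theorem \cite{HLX} gives $\dim E^{k+1}\ge\min([F:\Q],\dim E^k+\frac12\dim E)$. So the products of $k$ elements of $A$ span $F$ for some bounded $k$.

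By Lemma~\ref{lat}(c), the lattice $\kappa^{-1}\cO_F$ is not sparse for a suitable $\kappa=\kappa(\eps)$. The first step $N$ of the canonical filtration of $\cO_F$ is then $\kappa$-dense. If $a$ is a product of $k$ elements of $A$, then $aN$ is $\kappa M^k$-dense. A sum of $\kappa M^k$-dense lattices is $\kappa M^k$-dense, as one sees by filtering any quotient by their images. The sum of the $aN$ has full rank in $\cO_F$, so $F$ has root discriminant at most $(\kappa M^k)^2$.

Finally, by the conductor--discriminant formula, only finitely many abelian fields have bounded root discriminant.
\end{proof}

\end{document}
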